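\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\rr}{{\mathbb R}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\EE}{{\mathcal E}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\FF}{{\mathcal F}}
\newcommand{\MM}{{\mathcal M}}
\newcommand{\BB}{{\mathcal B}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\ep}{\varepsilon}
\newcommand{\lap}{\lessapprox}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title[Defocusing gZK in the critical space]{Large data global well-posedness in the critical space for the 2D defocusing generalized Zakharov-Kuznetsov equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the initial value problem (IVP) for the defocusing generalized Zakharov-Kuznetsov equation
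$$
u_t+\partial_x\Delta u-\partial_x(u^{k+1})=0,\qquad (x,y)\in\rr^2,
$$
with $k$ even. For all sufficiently large $k$, we prove that the IVP is globally well-posed for arbitrary real data in the scale-invariant space $\dot H^{s_k}(\rr^2)$, where $s_k=1-2/k$. The data need not be small, symmetric or localized, and no a priori bound on the solution is assumed. For every even $k\geq4$, we prove global well-posedness in $H^s(\rr^2)$, $s_k<s<1$, with norms that grow more slowly than any power of time.
\end{abstract}

\maketitle

\section{Introduction}

We consider the initial value problem (IVP) for the defocusing generalized Zakharov-Kuznetsov (gZK) equation in the plane,
\begin{equation}\label{IVP}
\left\{
\begin{array}{l}
u_t+\partial_x\Delta u-\partial_x(u^{k+1})=0,\qquad (x,y)\in\rr^2,\ \ t\in\rr,\\
u(x,y,0)=u_0(x,y).
\end{array}
\right.
\end{equation}
Here $u$ takes real values and $k\geq4$ is even. The quadratic member of this family was introduced by Zakharov and Kuznetsov \cite{ZK} in plasma physics. For functions independent of $y$, \eqref{IVP} is the defocusing generalized Korteweg-de Vries (KdV) equation.

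The flow preserves the mass and the energy,
\begin{equation}\label{cons}
\int_{\rr^2}u^2\,dxdy\qquad\text{and}\qquad
\int_{\rr^2}\Big\{\frac12|\nabla u|^2+\frac{u^{k+2}}{k+2}\Big\}\,dxdy.
\end{equation}
It also commutes with the dilations $u\mapsto\lambda^{2/k}u(\lambda x,\lambda y,\lambda^3t)$, which preserve the norm of $\dot H^{s_k}(\rr^2)$ for
$$
s_k=1-2/k.
$$
Since $0<s_k<1$, neither quantity in \eqref{cons} is at the critical level. Our purpose is to show that, for large $k$, every datum in $\dot H^{s_k}(\rr^2)$ nevertheless generates a global solution.

We first review what is known. The local theory is complete, and it rests on the method of Kenig, Ponce, and Vega \cite{KPV}, which Faminskii \cite{Fa} brought to the case $k=1$. Linares and Pastor \cite{LP} treated all $k\geq3$ in a range of Sobolev spaces containing $H^1$. The range $s>s_k$ was reached by Farah, Linares, and Pastor \cite{FLP} for $k>8$, and by Ribaud and Vento \cite{RV} for $k\geq4$. In \cite{Gr}, Gr\"unrock proved local well-posedness in $\dot H^{s_k}$, and global well-posedness for small data in that space. These results hold for both signs of the nonlinearity.

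For large data, the local theory and \eqref{cons} show that \eqref{IVP} is globally well-posed in $H^1$. Below $H^1$ there are global results for $k=1$ (see Shan, Wang, and Zhang \cite{SWZ}) and for $k=2$ (see \cite{LP} and Bhattacharya, Farah, and Roudenko \cite{BFR}). They use Bourgain's splitting of the data \cite{Bo} or the $I$-method \cite{CKSTT}. We know of no such result in the plane for $k\geq3$.

The same questions have been studied at length for the cubic Schr\"odinger equation in $\rr^3$, whose critical space is $\dot H^{1/2}$. Kenig and Merle \cite{KM} obtained global existence assuming that the critical norm stays bounded. Recently, Su and Zhao \cite{SZ} covered all $s>1/2$ (see \cite{NLS2} for two dimensions), and Chen, Shen, Su, Wu, and Zhao \cite{CSSWZ} reached $\dot H^{1/2}$ for radial data.

We now state our results. By the $H^1$ theory and persistence of regularity, real data in $H^\infty=\bigcap_nH^n$ give solutions in $C(\rr;H^\infty)$, which we call \emph{smooth solutions}. We say that \eqref{IVP} is \emph{globally well-posed} in a space $Z$ of real functions if, for every $T>0$, the map $u_0\mapsto u$ extends from $H^\infty$ to a locally Lipschitz map
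$$
Z\longrightarrow C([-T,T];Z)\cap L^{k+1}([-T,T]\times\rr^2).
$$
The extension is unique and solves \eqref{IVP} in the sense of distributions. It continues the local solutions of \cite{RV} and \cite{Gr}, because these also depend continuously on the data.

The first part of the paper deals with subcritical data.

\begin{theorem}\label{theorem1}
Let $k\geq4$ be even and $s_k<s<1$. Then \eqref{IVP} is globally well-posed in $H^s(\rr^2)$. Moreover,
\begin{equation}\label{growth}
\|u(t)\|_{H^s}\leq C\exp\big(C\sqrt{\log(2+|t|)}\,\big),
\end{equation}
where $C$ depends only on $k$, $s$ and $\|u_0\|_{H^s}$.
\end{theorem}

The proof uses Kato's smoothing identity \cite{Ka} with a weight that moves with the solution, namely the energy density of its low frequencies. Pairing high frequency mass with low frequency energy in this way, and then inducting on the frequency, is the strategy of Su and Zhao \cite{SZ} for the Schr\"odinger equation. Inductions of this kind go back to Dodson \cite{Do}. The other interactions are handled by an $L^q_x$ maximal function estimate, $q\geq4$, as in \cite{KPV} and \cite{LP}.

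The second part contains our main result.

\begin{theorem}\label{theorem2}
There exists $k_0$ such that, for every even $k\geq k_0$, the IVP \eqref{IVP} is globally well-posed in $\dot H^{s_k}(\rr^2)$ and in $H^{s_k}(\rr^2)$.
\end{theorem}

Let us explain why the endpoint needs a different argument. Dilate the solution so that a large frequency $N$ becomes $1$. It must then be followed for a time of order $N^3$, and the energy $\ep^2$ of its low frequencies is small. The proof of Theorem \ref{theorem1} gives control up to time $\exp(c\log^2(1/\ep))$. This is enough when $s>s_k$, as $\ep$ is then a negative power of $N$. When $s=s_k$, square summability only provides a sequence of $N$ with $\ep^2\ll1/\log N$. Hence we need control up to time $\exp(\ep^{-2})$.

A logarithmic gain of this sort is also set against exponential decay in frequency in \cite{CSSWZ}, where radial symmetry supplies a kernel that is integrable in time. Here the linear decay is not integrable, and it is slowest along two lines in frequency space where the phase degenerates. We proceed by alternating two steps. If the solution is small in $L^\infty$ beyond some frequency, then the smoothing estimate holds on much longer intervals at somewhat higher frequencies. Conversely, the smoothing estimate on long intervals makes the solution much smaller in $L^\infty$, outside a sparse set of times. The second step works because the moving weight sees only a small fraction of a wave whose frequencies are near a degenerate line. Each round cubes the $L^\infty$ bound and multiplies the frequency by a fixed power of $k$. This is affordable when $k$ is large.

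We have not tried to optimize $k_0$, and the value given by the proof is very large. The endpoint remains open for $4\leq k<k_0$. We also make no claim about scattering.

In Section \ref{linear} we prove the linear estimates and construct the moving weights. Section \ref{sub} contains the proof of Theorem \ref{theorem1}, and Section \ref{crit} that of Theorem \ref{theorem2}.

\vskip.3cm

\noindent{\bf Notation.} We put $p=k+1$ and $\langle r\rangle=(1+|r|^2)^{1/2}$. Constants in $\lesssim$ may depend on $k$. The \emph{spectrum} of a function is the support of its spatial Fourier transform, and $\|\cdot\|_q$ is the norm of $L^q(\rr^2)$. The letter $J$ denotes a compact time interval, and space-time norms and integrals are over $J\times\rr^2$ unless stated otherwise. Functions on $J\times\rr^2$, other than weights and majorants, are real and belong to $C^1(J;H^\infty)$. The letters $\lambda,\mu,N$ denote powers of $2$.

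\section{Preliminary results}\label{linear}

Following Gr\"unrock and Herr \cite{GH}, we use the variables $4^{-1/3}(x\pm\sqrt3y)$, which from now on are called $x=(x_1,x_2)$. After multiplying $u$ by a constant, the equation becomes
\begin{equation}\label{eq}
\LL u=\partial(u^p),\qquad \LL=\partial_t+\partial_1^3+\partial_2^3,\qquad \partial=\partial_1+\partial_2.
\end{equation}
Let $U(t)$ be the linear group. With $A_1=\partial_1-\frac12\partial_2$ and $A_2=\frac{\sqrt3}2\partial_2$ we have $\partial_1^3+\partial_2^3=\partial(A_1^2+A_2^2)$, and the energy is
$$
E(f)=\int e(f)\,dx,\qquad e(f)=\frac12\sum_{l=1}^2(A_lf)^2+\frac{f^{k+2}}{k+2}.
$$
If $u$ solves \eqref{eq}, so does $u^{(N)}(t,x)=N^{-2/k}u(t/N^3,x/N)$.

Frequencies are measured by $|\xi|=\max(|\xi_1|,|\xi_2|)$. Fix a smooth even $\chi$ with $0\leq\chi\leq1$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
$$
P_{\leq\lambda}=\chi(D_1/\lambda)\chi(D_2/\lambda),\qquad P_\lambda=P_{\leq\lambda}-P_{\leq\lambda/2},
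$$
and write $u_{\leq\lambda}$, $u_\lambda$ and $u_{>\lambda}=u-u_{\leq\lambda}$ accordingly. The spectrum of $u_\lambda$ lies in $\Omega_\lambda=\{\lambda/2\leq|\xi|\leq2\lambda\}$. We also need sharper cutoffs. For integers $m\geq1$, put
$$
\chi_m(r)=\chi\big((|r|-m+1)_+\big),\qquad S_m=\chi_m(D_1)\chi_m(D_2).
$$
The symbol of $S_m$ is $1$ for $|\xi|\leq m$ and $0$ for $|\xi|\geq m+1$. The kernel of $\chi_m(D)$ is $O_n(\min(m,|r|^{-1}\langle r\rangle^{-n}))$ for every $n$. Hence the kernel $K_m$ of $S_m$ satisfies
\begin{equation}\label{kernel}
\int\langle x\rangle^n|K_m(x)|\,dx\lesssim_n\log^2(2m).
\end{equation}

For a function $w$ on $J\times\rr^2$, let
$$
\|w\|_V=\sup_J\|w(t)\|_2+\sup_{t_0<t_1<\cdots}\Big(\sum_l\|U(-t_{l+1})w(t_{l+1})-U(-t_l)w(t_l)\|_2^2\Big)^{1/2},
$$
$$
Y(w)^2=Y(w;J)^2=\|w\|_V^2+\sup_{y\in\rr^2}\iint|w(t,x+y)|\,|\LL w(t,x)|\,dxdt.
$$
If $K$ is a finite measure on $\rr^2$, then $Y(K*w)\leq\|K\|\,Y(w)$. We also write
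$$
\|w\|_{\MM_q}=\|w\|_{L^q_{x_1}L^\infty_{x_2t}}+\|w\|_{L^q_{x_2}L^\infty_{x_1t}}.
$$
All constants in this section are independent of $J$.

\begin{lemma}[Strichartz and maximal function estimates]\label{lemmamax}
If the spectrum of $w$ lies in $\{|\xi|\leq2\lambda\}$, then
\begin{itemize}
\item[(i)] $\|w\|_{L^q_{tx}}\lesssim_q\lambda^{1-5/q}Y(w)$ for $6\leq q<\infty$;
\item[(ii)] $\|w\|_{\MM_q}\lesssim_q\lambda^{1-1/q}Y(w)$ for $4\leq q<\infty$;
\item[(iii)] $\sum_{n\in\mathbb Z}\sup_{t\in J\cap[n,n+1]}\|w(t)\|_\infty^4\lesssim\lambda^4Y(w)^4$ if $\lambda\geq1$.
\end{itemize}
\end{lemma}

\begin{proof}
By scaling we may take $\lambda=1$. The kernel of $U(t)P_{\leq2}^2$ is $K(t,x_1)K(t,x_2)$, where $K(t,r)=\frac1{2\pi}\int e^{i(r\xi+t\xi^3)}\chi(\xi/2)^2d\xi$. Van der Corput's lemma gives $|K|\lesssim\langle t\rangle^{-1/3}$, and integration by parts gives $|K|\lesssim\langle r\rangle^{-1}$ for $|r|\geq100|t|$. So the kernel is $O((1+|t|+|x|)^{-2/3})$. In particular the $L^{q'}\to L^q$ norm is $O(\langle t\rangle^{-\frac23(1-\frac2q)})$. For free solutions, the three estimates now follow from the $TT^*$ argument and Young's inequality.

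Each of the three norms satisfies $\|\sum_l1_{J_l}w_l\|^q\leq\sum_l\|w_l\|^q$ for disjoint intervals $J_l$, with $q=4$ in (iii). The general case thus follows from the embedding $V^2\subset U^q$, $q>2$ (see \cite[Section 2]{HHK}). This embedding states that $w=\sum_nc_nw^n$, where $\sum|c_n|\lesssim_q\|w\|_V$ and each $w^n$ has the form $\sum_l1_{J_l}U(t)\varphi_l$ with $\sum_l\|\varphi_l\|_2^q\leq1$.
\end{proof}

Let $\Omega=-\Omega$ be a closed set of frequencies and let $W(t,x)\geq0$. We denote by $[W]_\Omega$ the least constant such that
$$
\int_{J'}\!\int Ww^2\,dxdt\leq[W]_\Omega\,Y(w;J')^2
$$
for all intervals $J'\subset J$ and all $w$ with spectrum in $\Omega$. Forcing terms are measured by
$$
\|F\|_{N_\Omega}=\inf\big\{[W]_\Omega^{1/2}\|H\|_{L^2_{tx}}\,;\ |F|\leq W^{1/2}H\big\}.
$$
For $\Omega=\Omega_\lambda$ we write $[W]_\lambda$ and $N_\lambda$.

Both quantities are invariant under spatial translations. Both are subadditive in the function, and also under subdivision of $J$. (For $N_\Omega$, normalize $[W_l]_\Omega=\|H_l\|^2$ and take $W=\sum W_l$, $H^2=\sum H_l^2$.) In the same way, convolution with an $L^1$ kernel is bounded for both. The choice $W=1$ gives $\|F\|_{N_\Omega}\leq|J|\,\|F\|_{L^\infty_tL^2_x}$.

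\begin{lemma}\label{lemmaY}
If $w$ has spectrum in $\Omega$ and $t_0\in J$, then
$$
Y(w)\lesssim\|w(t_0)\|_2+\min\big(\|\LL w\|_{N_\Omega},\|\LL w\|_{L^1_tL^2_x}\big).
$$
\end{lemma}

\begin{proof}
The bound by $L^1_tL^2_x$ is immediate. Suppose that $|\LL w|\leq W^{1/2}H$, and put $n=[W]_\Omega^{1/2}\|H\|_{L^2_{tx}}$. Testing against free solutions gives
$$
\|U(-t'')w(t'')-U(-t')w(t')\|_2\leq[W]_\Omega^{1/2}\|H\|_{L^2([t',t'']\times\rr^2)}.
$$
Thus $\|w\|_V\lesssim\|w(t_0)\|_2+n$. By the Cauchy-Schwarz inequality, the second term of $Y(w)^2$ is at most $nY(w)$.
\end{proof}

Next we prove the smoothing effect for moving weights. Let $\psi_0\neq0$ be a real even Schwartz function on $\rr$ with spectrum in $[-1,1]$. For small $\nu>0$, put $\psi=\psi_0(\nu\,\cdot)$ and $\phi=c\,\psi^2*\langle\nu\,\cdot\rangle^{-2}$, where $c$ is chosen so that $\int\phi=1$. Then $\phi$ is comparable to $\nu\langle\nu\,\cdot\rangle^{-2}$, its spectrum lies in $[-2\nu,2\nu]$, and
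$$
|\phi''|+c\,(\psi')^2*\langle\nu\,\cdot\rangle^{-2}\leq C\nu^2\phi .
$$
Let $\sigma=\phi*\rho$ with $0\leq\rho\in L^1(\rr)$. Then $\|g\|_\sigma^2=\int\sigma(x_1)g^2dx$ is a positive superposition of the quantities $\|\psi(x_1-r)g\|_2^2$, $r\in\rr$. We have $\psi\partial_1g=\partial_1(\psi g)-\psi'g$, and multiplication by $\psi$ moves the spectrum by at most $\nu$. By Plancherel's theorem we can therefore fix $\nu\leq1/2$ so that $|\phi''|\leq\phi$ and
\begin{equation}\label{bern}
(R_--\tfrac1{10})\|g\|_\sigma\leq\|\partial_1g\|_\sigma\leq(R_++\tfrac1{10})\|g\|_\sigma
\end{equation}
whenever $R_-\leq|\xi_1|\leq R_+$ on the spectrum of $g$.

Let $R\geq1$ be an integer. We say that $\sigma(t,\cdot)=\phi*\rho(t,\cdot)$, with $\rho\geq0$, is an \emph{$R$-slow weight of size $K$} if there are integrable functions $Q$ and $r$ with
$$
\partial_t\sigma=Q'+r,\qquad Q\leq3(R+\tfrac32)^2\sigma,\qquad \sup_J\|\sigma(t)\|_{L^1}+\|r\|_{L^1(J\times\rr)}\leq K.
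$$
Here the prime is the spatial derivative.

\begin{lemma}[Smoothing effect]\label{lemmakato}
Let $\sigma$ be $R$-slow of size $K$. If $|\xi_1|\geq R'\geq R+2$ on the spectrum of $w$, then
$$
\iint\sigma(t,x_1)w^2\,dxdt\lesssim\frac{K}{R'^2-R^2}\,Y(w)^2.
$$
The same holds with the roles of $x_1$ and $x_2$ exchanged.
\end{lemma}

\begin{proof}
Let $\Phi=\int_{-\infty}^{x_1}\sigma$, so that $0\leq\Phi\leq K$. Integration by parts gives
$$
\frac d{dt}\int\Phi w^2=-3\int\sigma(\partial_1w)^2+\int\Big(\sigma''+Q+\int_{-\infty}^{x_1}r\Big)w^2+2\int\Phi\,w\,\LL w.
$$
Since $R'-R\geq2$, we have
$$
3(R'-\tfrac1{10})^2-3(R+\tfrac32)^2-1\geq\tfrac35(R'^2-R^2).
$$
It remains to apply \eqref{bern} and integrate over $J$.
\end{proof}

\begin{corollary}\label{corweights}
{\rm(i)} Suppose that $W(t,x)\leq\sigma_i(t,x_i)$ for $i=1,2$, where $\sigma_1$ and $\sigma_2$ are $R$-slow of size $K$. Then $[W]_{\{|\xi|\geq R+4\}}\lesssim K$, and $[W]_\lambda\lesssim\lambda^{-2}K$ for $\lambda\geq32R$.

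{\rm(ii)} For all $\lambda$ and $q\geq1$, we have $[\,|f|^q]_\lambda\lesssim\lambda^{-2}\|f\|_{\MM_q}^q$.
\end{corollary}

\begin{proof}
For (i), split $w=(1-T)w+Tw$, where $T=\chi_{R+2}(D_1)$ in the first case and $T=\chi(8D_1/\lambda)$ in the second. Apply Lemma \ref{lemmakato} to the first piece in the variable $x_1$ and to the second piece in $x_2$. In the first case the factor $(R'^2-R^2)^{-1}\leq1/R$ absorbs the logarithmic norm of the kernel of $T$.

For (ii), rescale to $\lambda=32$ and split $w$ in the same way. Let $W_1=\sup_{t,x_2}|f|^q$. The first piece $w_1$ has bounded spectrum, so $\int W_1w_1^2\lesssim\int(\phi*W_1)w_1^2$. The weight $\phi*W_1$ is $1$-slow, with $Q=r=0$. The second piece is symmetric.
\end{proof}

Our moving weights come from the energy density. For a function $f$, define
$$
f^*(x)=\sup_{y}\frac{|f(y)|}{1+|x-y|},\qquad
\sigma_1[f]=\phi*\int e(f)\,dx_2,\qquad\sigma_2[f]=\phi*\int e(f)\,dx_1 .
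$$

\begin{lemma}\label{lemmaenergy}
Let the spectrum of $f$ lie in $\{|\xi|\leq R+1\}$.
\begin{itemize}
\item[(i)] We have $f^*(x)^{k/2+2}\lesssim R\,\sigma_i[f](x_i)$ for $i=1,2$.
\item[(ii)] Suppose that $\LL f=\partial(f^p+G)$. Put
$$
r_1=\phi*\int\Big\{\sum_lA_lf\,A_l\partial G+f^p\partial G\Big\}dx_2,
$$
and define $r_2$ by integrating in $x_1$ instead. Then $|E(f(t))-E(f(t'))|\leq\|r_1\|_{L^1}$ on $J$. Moreover, there is $c_0=c_0(k)>0$ such that, if $\|f\|_{L^\infty_{tx}}\leq c_0$, then $\sigma_i[f]$ is $R$-slow of size $\sup_JE(f)+\|r_i\|_{L^1}$.
\end{itemize}
\end{lemma}

\begin{proof}
We treat $i=1$. The other case follows because $e(f)$ and \eqref{eq} are symmetric in $x_1,x_2$.

Let $q=k/2+2\geq4$. By the fundamental theorem of calculus,
$$
\sup_{x_2}|f|^q\lesssim\int|f|^{k/2+1}|\partial_2f|\,dx_2\lesssim\int e(f)\,dx_2.
$$
Since $f=\chi(D_1/2R)f$, Jensen's inequality gives $\sup_{x_2}|f|^q\lesssim R\sigma_1[f]$. Part (i) follows because $\sigma_1[f](y_1)\lesssim\langle x_1-y_1\rangle^2\sigma_1[f](x_1)$.

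For (ii), insert the equation in $\partial_te(f)=\sum_lA_lf\,A_lf_t+f^pf_t$. We obtain $\partial_t\sigma_1[f]=Q'+r_1$, where
$$
Q=\phi*\int\Big\{\frac32\sum_l(\partial_1A_lf)^2+Q_0\Big\}dx_2-\phi''*\int\frac12\sum_l(A_lf)^2dx_2,
$$
$$
Q_0=A_1f\,\partial(f^p)-f^p\sum_lA_l^2f+\frac12f^{2p}.
$$
Integration in $x_1$ gives the first assertion. Next,
$$
|Q_0|\lesssim c_0^{k/2}\big(|\nabla f|^2+R^{-1}|\nabla^2f|^2+Rf^{k+2}\big).
$$
By \eqref{bern} and Plancherel's theorem in $x_2$, we get $\phi*\int|Q_0|\,dx_2\leq R\sigma_1[f]$ if $c_0$ is small. Using \eqref{bern} again,
$$
Q\leq\big(3(R+\tfrac{11}{10})^2+R+1\big)\sigma_1[f]\leq3(R+\tfrac32)^2\sigma_1[f].\qedhere
$$
\end{proof}

We shall take $f=S_Rv$ and $G=S_R(v^p)-(S_Rv)^p$. Then $r_i$ is the sum of two multilinear expressions in $v$, of degrees $p+1$ and $2p$. The last lemma of this section locates their frequencies.

\begin{lemma}\label{lemmasupport}
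In either expression, replace the occurrences of $v$ by functions $v_l$ with spectra in $\{|\xi|\leq M_l\}$, labelled so that $M_1\geq M_2\geq\cdots\geq1$. The result vanishes in each of the following cases:
\begin{itemize}
\item[(a)] $pM_1\leq R$;
\item[(b)] $M_1+2pM_3\leq R$;
\item[(c)] $|\xi|>M_2+2pM_3$ on the spectrum of $v_1$.
\end{itemize}
\end{lemma}

\begin{proof}
Integration in one variable, followed by convolution with $\phi$, annihilates functions with spectrum in $\{|\xi|>1\}$. This proves (c). In case (a), the factor $G$ is zero.

In case (b), $S_Rv_l=v_l$ for all $l$, so $G$ is $S_R-1$ applied to a product of $p$ inputs. It vanishes unless both $v_1$ and $v_2$ are among them. If they are, the spectrum of $G$ lies in $\{|\xi|\geq R\}$ and that of the other factor in $\{|\xi|\leq pM_3\}$. Since $R-pM_3>1$, the result is again zero.
\end{proof}

\section{Proof of Theorem \ref{theorem1}}\label{sub}

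In this section $k\geq4$ is even and $u$ is a smooth solution of \eqref{eq}. For $1/2\leq s\leq1$, set
$$
\EE_s(f)=E(f_{\leq1})+\sum_{\lambda\geq2}\lambda^{2s}\|f_\lambda\|_2^2,\qquad
\Sigma_s(u)^2=\sum_{\lambda\geq2}\lambda^{2s}Y(u_\lambda)^2.
$$
Note that $s_k\geq1/2$. Interpolating between $L^2_{tx}$ and Lemma \ref{lemmamax}(i) with $q=k+2$, we find $\vartheta>0$ such that
\begin{equation}\label{Lp}
\|u_{>1}\|_{L^p_{tx}}\lesssim|J|^\vartheta\,\Sigma_{s_k}(u).
\end{equation}
The action of the low frequencies on the high ones is measured by
$$
\CC(u;J)=\sup_{\lambda\geq2}\lambda^2[u_{\leq1}^k]_\lambda+\sum_{\lambda\geq2}\|P_\lambda\partial(u_{\leq1}^p)\|_{N_\lambda}.
$$
Only the terms with $\lambda\leq4p$ appear in the sum, and $\CC$ is subadditive in $J$. We first show that smallness of $\CC$ controls the solution, and that it improves quadratically at a higher frequency.

\begin{proposition}\label{propstep}
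There exist $\alpha_0>0$ and a power of two $B\geq4p$, depending only on $k$, with the following property. Let $J=[t_0,t_1]$ and suppose that
$$
\alpha:=\CC(u;J)+\EE_{s_k}(u(t_0))^{1/2}\leq\alpha_0.
$$
Then
\begin{itemize}
\item[(i)] $\sup_J\EE_s(u)+\Sigma_s(u)^2\lesssim\EE_s(u(t_0))+\CC(u;J)^2$ for $1/2\leq s\leq1$;
\item[(ii)] $[u_{\leq\mu}^k]_\lambda\lesssim\alpha\mu\lambda^{-2}$ for $\mu\geq1$ and $\lambda\geq2$;
\item[(iii)] $[\,|u_{\leq B}|^q]_\lambda\lesssim\alpha^2\lambda^{-2}$ for $\lambda\geq B$ and $k/2+2\leq q\leq k$;
\item[(iv)] $\CC(u^{(B)};B^3J)\lesssim\alpha^2$.
\end{itemize}
\end{proposition}

\begin{proof}
Put $\beta=\CC(u;J)+\Sigma_{s_k}(u)^k$. Lemma \ref{lemmamax}(ii) gives
$$
\|u_{\leq\mu}-u_{\leq1}\|_{\MM_k}\lesssim\mu^{1/k}\Sigma_{s_k}(u).
$$
By Corollary \ref{corweights}(ii), it follows that
\begin{equation}\label{b1}
[u_{\leq\mu}^k]_\lambda\lesssim\beta\mu\lambda^{-2},\qquad\mu\geq1,\quad\lambda\geq2.
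\end{equation}
Write $u^p=u_{\leq1}^p+\sum_{\mu\geq2}(u_{\leq\mu}^p-u_{\leq\mu/2}^p)$. The $\mu$-th term is $O(W|u_\mu|)$ with $W=u_{\leq\mu}^k+u_{\leq\mu/2}^k$. Hence
\begin{equation}\label{b2}
\|P_\lambda\partial(u_{\leq\mu}^p-u_{\leq\mu/2}^p)\|_{N_\lambda}
\lesssim\lambda[W]_\lambda^{1/2}[W]_\mu^{1/2}Y(u_\mu)\lesssim\beta\,Y(u_\mu).
\end{equation}
The left side vanishes unless $\mu\geq\lambda/(4p)$. Lemma \ref{lemmaY} and Schur's test then give
$$
\Sigma_s(u)\lesssim\EE_s(u(t_0))^{1/2}+\CC(u;J)+\beta\,\Sigma_s(u).
$$
Take $s=s_k$ and argue by continuity in $t_1$. We get $\Sigma_{s_k}(u)\lesssim\alpha$, and so $\beta\lesssim\alpha$. This proves (ii) and the bound for $\Sigma_s(u)$ in (i).

Now let $R=24p^2$ and $f=S_Ru$. We claim that, as long as $E(u_{\leq1})\leq1$, the functions $r_i$ of Lemma \ref{lemmaenergy} satisfy
\begin{equation}\label{b3}
\|r_i\|_{L^1}\lesssim\alpha\,\Sigma_{1/2}(u)^2.
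\end{equation}
Expand each input into $u_{\leq1}$, to which we give the index $\mu=1$, and the pieces $u_\mu$, $\mu\geq2$. Order the indices as $\mu_1\geq\mu_2\geq\cdots$. By Lemma \ref{lemmasupport}(a),(c), a nonzero term has $2p\mu_1>R$ and $\mu_1\leq12p\mu_2$. In particular $\mu_2\geq2$.

All the multipliers in $r_i$ act on bounded spectra and have integrable kernels. So it suffices to estimate the integral of a product of translates of the pieces. By \eqref{b1} and the arithmetic-geometric mean inequality, the modulus $W$ of the product of the pieces numbered $3,\dots,k+2$ satisfies
$$
[W]_\lambda\lesssim\alpha\lambda^{-2}(\mu_3\cdots\mu_{k+2})^{1/k}.
$$
In degree $2p$ there are $k$ further pieces, and each is $O(\mu_l^{2/k})$ in $L^\infty$. After summing over $\mu_l\leq\mu_2$ for $l\geq3$, we are left with
$$
\alpha\sum_{\mu_1\sim\mu_2\geq2}(\mu_1\mu_2)^{-1}\mu_2^3\,Y(u_{\mu_1})Y(u_{\mu_2}),
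$$
and \eqref{b3} follows.

We have $E(u_{\leq1})\lesssim E(f)$ and $E(f(t_0))\lesssim\EE_{1/2}(u(t_0))$. Thus \eqref{b3}, Lemma \ref{lemmaenergy}(ii) and another continuity argument complete the proof of (i). They also show that $\sigma_i[f]$ is $R$-slow of size $O(\alpha^2)$.

Choose $B\geq32R$. Since $|u_{\leq1}|\lesssim f^*\leq1$, Lemma \ref{lemmaenergy}(i) gives
$$
|u_{\leq B}|^q\lesssim\min_i\sigma_i[f]+|u_{\leq B}-u_{\leq1}|^q.
$$
Then (iii) follows from Corollary \ref{corweights} and Lemma \ref{lemmamax}(ii). Finally, $P_\lambda(u_{\leq1}^p)=0$ for $\lambda\geq2B$. For such $\lambda$, \eqref{b2} gives $\|P_\lambda\partial(u_{\leq B}^p)\|_{N_\lambda}\lesssim\alpha^2$. Together with (iii), this is (iv) after rescaling.
\end{proof}

On short intervals $\CC$ can be estimated directly.

\begin{lemma}\label{lemmashort}
If $|J|\leq1$ and $\sup_JE(u_{\leq1})\leq\ep^2\leq1$, then
$$
\CC(u;J)\lesssim\ep^2+\|u_{>1}\|_{L^p_{tx}}^{pk}.
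$$
\end{lemma}

\begin{proof}
Let $f=u_{\leq1}$. By Lemma \ref{lemmaenergy}(i), the norms of $f(t)$ in $L^\infty$, $L^k_{x_1}L^\infty_{x_2}$ and $L^k_{x_2}L^\infty_{x_1}$ are $O(\ep^{2/k})$. Hence $\|f^p\|_2\lesssim\ep^2$, which bounds the second part of $\CC$. Since $|u|^p\lesssim|f|^p+|u_{>1}|^p$, Young's inequality gives
\begin{equation}\label{b4}
\|\LL f\|_2\lesssim\ep^2+\|u_{>1}\|_p^p.
\end{equation}
Therefore $\|\partial_tf\|_2\lesssim\ep+\|u_{>1}\|_p^p$. By Bernstein's inequality, $\|f\|_{\MM_k}\lesssim\ep^{2/k}+\|u_{>1}\|_{L^p_{tx}}^p$. Now apply Corollary \ref{corweights}(ii).
\end{proof}

\begin{proposition}\label{propalmost}
There exist $c,\ep_0>0$ such that the following holds. If $s_k\leq s\leq1$ and $\EE_s(u(0))\leq\ep^2\leq\ep_0^2$, then
$$
\CC(u;J)+\sup_J\EE_s(u)\lesssim\ep^2,\qquad J=[0,\exp(c\log^2(1/\ep))].
$$
\end{proposition}

\begin{proof}
Let $A$ be a large constant and let $\ep$ be small in terms of $A$. Call $T$ \emph{admissible for $\ep$} if, for every smooth solution and every $J$ with $|J|\leq T$,
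$$
\sup_J\EE_{s_k}(u)\leq\ep^2\quad\Longrightarrow\quad\CC(u;J)\leq A\ep^2.
$$

We first check that $T=1$ is admissible. By Lemma \ref{lemmashort} and the smoothness of $u$, the conclusion holds on all sufficiently short subintervals of $J$. Suppose it holds on those of length $\tau$. Then $\CC\leq2A\ep^2$ on those of length $2\tau$. There, Proposition \ref{propstep}(i) and \eqref{Lp} give $\|u_{>1}\|_{L^p_{tx}}\lesssim\ep$, and Lemma \ref{lemmashort} restores the bound $A\ep^2$. After finitely many doublings we reach $J$.

Next, there is $K=K(k)\geq2$ with $\EE_{s_k}(f^{(1/B)})\leq K^2\EE_{s_k}(f)$ for all $f$. Suppose that $T$ is admissible for $K\ep$. Let $n=\lfloor\ep^{-1/2}\rfloor$, and assume that $|J|\leq nT$ and $\sup_J\EE_{s_k}(u)\leq\ep^2$. By subadditivity,
$$
\CC(u^{(1/B)};B^{-3}J)\leq nAK^2\ep^2\leq\ep.
$$
Proposition \ref{propstep}(iv), applied to $u^{(1/B)}$, gives $\CC(u;J)\leq C(K+1)^2\ep^2\leq A\ep^2$. So $nT$ is admissible for $\ep$. Iterating about $\log(1/\ep)/\log K$ times, we see that $\exp(c'\log^2(1/\ep))$ is admissible for $\ep$, for some $c'>0$.

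To conclude, let $K_1$ be large and $c=c'/2$. Consider an initial segment of $J$ on which $\EE_s(u)\leq K_1^2\ep^2$. There $\CC\leq AK_1^2\ep^2\leq\ep$. Proposition \ref{propstep}(i) then gives $\EE_s(u)\leq C\ep^2$, with $C$ independent of $K_1$. The result follows by continuity.
\end{proof}

The next lemma allows us to pass from smooth to rough data in both theorems.

\begin{lemma}\label{lemmadiff}
Let $Z=H^s$ with $s_k\leq s<1$, or $Z=\dot H^s$ with $s=s_k$. There is $\alpha_1\in(0,\alpha_0]$ with the following property. Let $u,\tilde u$ be smooth solutions whose data have norm at most $M$ in $Z$. Suppose that $\CC(u;[0,T])+\EE_s(u(0))^{1/2}\leq\alpha_1$, and likewise for $\tilde u$. Then, on $[0,T]$,
$$
\|u-\tilde u\|_{L^\infty_tZ}+\|u-\tilde u\|_{L^p_{tx}}\leq C(M,T)\|u(0)-\tilde u(0)\|_Z.
$$
\end{lemma}

\begin{proof}
For functions with spectrum in $\{|\xi|\leq2\}$ we have $\|f\|_k\lesssim\|f\|_Z\lesssim\|f\|_2$. By Proposition \ref{propstep}(i), \eqref{Lp} and \eqref{b4}, both solutions are bounded in $L^\infty_tZ\cap L^p_{tx}$ by some $M'=M'(M,T)$.

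Let $w=u-\tilde u$, and let $J=[t_0,t_1]\subset[0,T]$ have length at most $1$. Put
$$
D=\|w_{\leq1}\|_{L^\infty_tZ}+\|\LL w_{\leq1}\|_{L^1_tL^2_x}+\Sigma_s(w).
$$
We may assume $\vartheta\leq1/p$, and then $\|w\|_{L^p_{tx}}\lesssim|J|^\vartheta D$ as in \eqref{Lp}. The inequalities of H\"older and Bernstein give
$$
\|\LL w_{\leq1}\|_{L^1_tL^2_x}+\sum_{\lambda\geq2}\|P_\lambda\partial(u_{\leq1}^p-\tilde u_{\leq1}^p)\|_{N_\lambda}\lesssim(M')^k|J|^\vartheta D.
$$
Also $\|w_{\leq1}\|_{\MM_k}\lesssim\|w_{\leq1}(t_0)\|_k+\|\partial_tw_{\leq1}\|_{L^1_tL^k_x}\lesssim D$. As in \eqref{b1}, it follows that $[w_{\leq\mu}^k]_\lambda\lesssim D^k\mu\lambda^{-2}$.

Let $V=|u_{\leq\mu}|+|u_{\leq\mu/2}|+|\tilde u_{\leq\mu}|+|\tilde u_{\leq\mu/2}|$. The difference between $u_{\leq\mu}^p-u_{\leq\mu/2}^p$ and the same expression for $\tilde u$ is at most a constant times
$$
V^k|w_\mu|+D\big(V^k+D^{-k}w_{\leq\mu}^k+D^{-k}w_{\leq\mu/2}^k\big)|\tilde u_\mu|.
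$$
Its contribution to $\|\LL w_\lambda\|_{N_\lambda}$ is therefore $O(\alpha_1Y(w_\mu)+DY(\tilde u_\mu))$, as in \eqref{b2}. Since $\Sigma_s(\tilde u)\lesssim\alpha_1$, summation gives
$$
D\lesssim\|w(t_0)\|_Z+\big(\alpha_1+(M')^k|J|^\vartheta\big)D.
$$
We take $\alpha_1$ and $|J|$ small and iterate over $[0,T]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem1}]
By the symmetry $(t,x)\mapsto(-t,-x)$, we need only consider $[0,T]$ with $T\geq2$. Let $u_0\in H^\infty$ with $\|u_0\|_{H^s}\leq M$. The Gagliardo-Nirenberg and Sobolev inequalities give
\begin{equation}\label{GN}
E(f)\lesssim\big(1+\|f\|_{\dot H^{s_k}}^k\big)\|\nabla f\|_2^2.
\end{equation}
Hence $\EE_s(u_0^{(N)})\leq\ep^2$ with $\ep=C(M)N^{s_k-s}$. We can choose $N$, with $\log N\leq C(M,s)\sqrt{\log T}$, so that $\ep$ is as small as required and $\exp(c\log^2(1/\ep))\geq N^3T$. Then Proposition \ref{propalmost} applies to $u^{(N)}$ on $[0,N^3T]$. Undoing the dilation and using the conservation of mass, we get $\|u(t)\|_{H^s}\leq C(M)N$ on $[0,T]$, which is \eqref{growth}.

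By Lemma \ref{lemmadiff}, the solution map is Lipschitz on the smooth data in each ball of $H^s$. It therefore extends by density.
\end{proof}

\section{Global well-posedness in the critical space}\label{crit}

We shall deduce Theorem \ref{theorem2} from the following estimate on exponentially long intervals.

\begin{proposition}\label{propmain}
Let $k\geq k_0$ be even, $L\geq L_0(k)$ and $\ep=(\log L)^{-1/2}$. If a smooth solution satisfies
$$
\EE_{s_k}(u(0))\leq\alpha_0^2/4\qquad\text{and}\qquad\EE_{1/2}(u(0))\leq\ep^2,
$$
then $\CC(u;[0,L])\leq\ep$.
\end{proposition}

\subsection{Auxiliary results}

Let $u$ be as in Proposition \ref{propmain}. Throughout this subsection we assume that
\begin{equation}\label{boot}
\CC(u;[0,T_0])\leq\ep\qquad\text{for some }T_0\leq L.
\end{equation}
Our goal is to replace $\ep$ by $\ep/2$. By Proposition \ref{propstep}, we have $\EE_{1/2}(u)\lesssim\ep^2$ and $\Sigma_{s_k}(u)\lesssim1$ on $[0,T_0]$.

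We begin by removing the high frequencies. Fix a power of two $B'\geq4pB$. Put $\ell=u_{\leq B}$ and $\tilde v=u_{\leq B'}$. By Taylor's formula at $\ell$,
$$
|u^p-\tilde v^p-p\ell^k(u-\tilde v)|\lesssim\sum_{g\in\{u-\ell,\ \tilde v-\ell\}}\big(|\ell|^{k-1}g^2+|g|^p\big).
$$
The right side has integral $O(1)$, by Proposition \ref{propstep}(iii) and Lemma \ref{lemmamax}(i). Also $P_{\leq B}(\ell^k(u-\tilde v))=0$. By Bernstein's inequality, we obtain
\begin{equation}\label{c1}
\|P_{\leq B}(u^p-\tilde v^p)\|_{L^1_tL^2_x}\lesssim1.
\end{equation}
Furthermore, $E(\tilde v)\lesssim\ep^2$. Hence $\|P_\mu\tilde v\|_\infty\lesssim\ep$ and $\|P_{\leq\mu}\tilde v\|_\infty\lesssim\mu^{2/(k+2)}$ for all $\mu$. These two bounds give $\|\tilde v\|_\infty\lesssim\ep\log(1/\ep)$.

Now let $\Lambda$ be the least power of two above $(\log L)^{\sqrt k}$, and set
$$
\eta=(\log L)^{-k/80},\qquad\delta_0=\eta^{1/2}.
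$$
We write $A_1\lap A_2$ if $A_1\leq\Lambda^CA_2$ for all $L\geq L_0(k)$, where $C$ is an \emph{absolute} constant. This notation absorbs $\log L$, constants depending on $k$, and powers of $\log\Lambda$ depending on $k$. Only finitely many exponents $C$ will occur, so we may choose $k_0$ such that
\begin{equation}\label{absorb}
\Lambda^C\leq\delta_0^{-1/2}\qquad\text{for each of them}.
\end{equation}

We work with $v=\tilde v^{(1/\Lambda)}$ on $[0,T]$, where $T=T_0/\Lambda^3\leq L$. Its spectrum lies in $\{|\xi|\leq\Lambda^2\}$. Since $\Lambda^{2/k}\leq2(\log L)^{2/\sqrt k}$, we have
\begin{equation}\label{c2}
E(v)\leq1,\qquad\|v\|_\infty\leq\ep^{1/2},\qquad\|v\|_\infty^{k/20}\leq\eta.
\end{equation}
Let $\Pi=P_{\leq B\Lambda}$. By \eqref{c1},
\begin{equation}\label{c3}
\LL\Pi v=\partial\Pi(v^p)+\partial G_0,\qquad\|G_0\|_{L^1_tL^2_x}\lap1.
\end{equation}
Write $h_m=(1-S_m)v$, and $h_0=v$. For integers $R\geq2$, Duhamel's formula gives
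\begin{equation}\label{c4}
h_R=(1-S_R)z+d_R,\qquad d_R(t)=\int_0^tU(t-t')F_R(t')\,dt',
\end{equation}
where $F_R=(1-S_R)\partial\Pi(v^p)$ and
$$
z=(v-\Pi v)+U(t)(1-S_1)\Pi v(0)+\int_0^tU(t-t')\partial G_0(t')\,dt'.
$$
The function $z$ is a sum of $O(1)$ terms, each with $Y(\,\cdot\,;[0,T])\lap1$. In particular $\|d_R(t)\|_2\lap1$ for all $t$.

We record some facts about $v^*$. It satisfies $v^*(x)\leq(1+|x-y|)v^*(y)$. By \eqref{kernel}, for $m\leq\Lambda^2$ we have $(S_mg)^*\lesssim g^*\log^2\Lambda$. For the same reason, the operators $S_m$ and $P_{\leq\lambda}$, $1\leq\lambda\leq\Lambda^2$, composed with at most two derivatives, have norm $\lap1$ on $L^2((v^*)^qdx)$ for $|q|\leq2k$. If the spectrum of $g$ lies in $\{|\xi|\leq\Lambda^2\}$, then $g=P_{\leq\Lambda^2}g$, and Jensen's inequality gives
\begin{equation}\label{peetre}
(g^*)^q\lap\langle\,\cdot\,\rangle^{-q}*|g|^q,\qquad4\leq q\leq2k.
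\end{equation}
In particular $\int(v^*)^{k+2}dx\lap1$.

Set $\kappa=9k/10$ and $\kappa_0=4k/5-2$, so that $2\kappa=\kappa_0+(k+2)$. For $I\subset[0,T]$, the quantity to be estimated is
$$
X_m(I)=\int_I\!\int(v^*)^\kappa h_m^2\,dxdt,\qquad m\geq1.
$$
Since $h_{m'}=(1-S_{m'})h_m$ for $m'>m$, we have
\begin{equation}\label{mono}
X_{m'}(I)\lap X_m(I)\lap|I|,\qquad\|h_{m'}\|_\infty\lap\|h_m\|_\infty\qquad(m'\geq m).
\end{equation}

An \emph{amplitude bound on $I$} is a nonincreasing function $a:\rr\to(0,1]$, equal to $1$ on $(-\infty,0]$, such that $\|h_m(t)\|_\infty\leq a(m)$ for all $t\in I$ and $m\geq0$. By \eqref{c2}, $a\equiv1$ is always one. Put $\Gamma=100p^2$. From now on $R$ is an integer with $\Gamma^2\leq R\leq\Lambda^{1/2}$. Given $a$, we define
$$
\omega(R,m)=a\Big(\frac{R-m}\Gamma-\Gamma\Big),\qquad
\FF_R(I)=\eta\sum_{R/\Gamma\leq m\leq R}\omega(R,m)X_m(I).
$$
The next lemma says that a long jump in frequency, from $m$ to $R$, needs an additional factor of high frequency, and therefore gains $\omega(R,m)$.

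\begin{lemma}\label{lemmagraded}
Let $a$ be an amplitude bound on $J$, and let $H_R=(v^*)^{-(k+2)/2}|F_R|$. Let $r_1,r_2$ be the functions associated with $f=S_{R-4}v$ by Lemma \ref{lemmaenergy}. Then, for $k+2\leq q\leq2k$,
$$
\|H_R\|_{L^2_{tx}}^2+\iint(h_{R-4}^*)^q\lap\FF_R(J),\qquad\|r_i\|_{L^1}\lap1+\FF_R(J).
$$
\end{lemma}

\begin{proof}
The bound for $h_{R-4}^*$ follows from \eqref{peetre}, because $\omega(R,R-4)=1$ and $|h_{R-4}|^q\lap\eta(v^*)^\kappa h_{R-4}^2$.

For the other two, write $v=\sum_{m=1}^{\Lambda^2}\Delta_m$ with $\Delta_m=h_{m-1}-h_m$. The spectrum of $\Delta_m$ lies in $\{m-1\leq|\xi|\leq m+1\}$, and $\|\Delta_m\|_\infty\leq2a(m-1)$.

In the expansion of $v^p$, fix the positions and the values $m_1\geq m_2$ of the two largest indices, breaking ties by position. There are $\lap1$ choices. Each of the other factors then sums to $S_{m_2}v$ or $S_{m_2-1}v$, where $S_0=0$. Thus each term has modulus
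$$
\lap a(m_2-1)\,(v^*)^{k-1}|\Delta_{m_1}|.
$$
It contributes to $F_R$ only if $m_1+1+k(m_2+1)>R$. In that case $m=\min(m_1-1,R)$ satisfies $m\geq R/\Gamma$ and $a(m_2-1)\leq\omega(R,m)$. Since $2(k-1)-(k+2)\geq\kappa+k/20$, the bound for $H_R$ follows from \eqref{c2} and \eqref{mono}.

By \eqref{c3}, we have $\LL f=\partial(f^p+G)$ with $G=S_{R-4}(v^p)-f^p+S_{R-4}G_0$. The contribution of $G_0$ to $\|r_i\|_{L^1}$ is $\lap1$, because $\|\nabla f\|_2+\|f^p\|_2\lap1$. In the remaining multilinear expressions we fix the three largest indices $m_1\geq m_2\geq m_3$ and sum over the others as before. By Lemma \ref{lemmasupport}, a nonzero term has
\begin{gather*}
p(m_1+1)>R-4,\qquad m_1+1+2p(m_3+1)>R-4,\\
m_1-1\leq m_2+1+2p(m_3+1).
\end{gather*}
Hence $m=\min(m_2-1,R)$ satisfies $m\geq R/\Gamma$ and $a(m_3-1)\leq\omega(R,m)$.

The expressions contain at most three derivatives, and each cutoff costs only $\log^2\Lambda$. There are at least $k-1\geq\kappa+k/20$ factors besides the three chosen ones. We bound them by $v^*$, place $\Delta_{m_3}$ in $L^\infty$, and apply the Cauchy-Schwarz inequality to $\Delta_{m_1}$ and $\Delta_{m_2}$. The term is then $\lap\eta\,\omega(R,m)X_m(J)$.
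\end{proof}

We call an interval $J$ \emph{$R$-regular} if $\FF_R(J)\leq1$ for some amplitude bound on $J$. Put $\Omega^R=\{R\leq|\xi|\leq\Lambda^2\}$.

The phase $\xi_1^3+\xi_2^3$ degenerates on the coordinate axes. Accordingly, for $0<\theta\leq1$ we split a free solution $w$ with spectrum in $\Omega^R$ as $w=w^{\rm d}+w^{\rm n}$, where
$$
w^{\rm d}=\chi(D_1/\theta)w+\chi(D_2/\theta)w,\qquad
w^{\rm n}=(1-\chi(D_1/\theta))(1-\chi(D_2/\theta))w.
$$
Bernstein's inequality gives
\begin{equation}\label{deg}
\|w^{\rm d}(t)\|_\infty\lap\theta^{1/2}\|w(0)\|_2.
\end{equation}
By van der Corput's lemma in each variable, the kernel of
$$
U(t)P_{\leq\Lambda^2}(1-\chi(D_1/\theta))(1-\chi(D_2/\theta))
$$
is $O((\theta|t|)^{-1})$. Also $\|F_R(t')\|_1\lap\|H_R(t')\|_2$. Consequently, if $w(t)=\int_IU(t-t')F_R(t')\,dt'$, $|I|\leq\tau$ and $\operatorname{dist}(t,I)\geq\tau/2$, then
\begin{equation}\label{nondeg}
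\|w^{\rm n}(t)\|_\infty\lap\theta^{-1}\tau^{-1/2}\|H_R\|_{L^2(I\times\rr^2)}.
\end{equation}

\begin{lemma}\label{lemmaregular}
On an $R$-regular interval $J$, the following hold.
\begin{itemize}
\item[(i)] $[(v^*)^{\kappa_0}]_{\Omega^R}\lap1$, and $Y(d_R)+X_R(J)\lap1$.
\item[(ii)] $\|F_R\|_{N_{\Omega^R}}\lap\|H_R\|_{L^2_{tx}}$ on every subinterval.
\item[(iii)] Every free solution $w$ with spectrum in $\Omega^R$ satisfies
$$
\iint(v^*)^{k+2}(w^{\rm d})^2\lap\theta\,\|w(0)\|_2^2.
$$
\end{itemize}
\end{lemma}

\begin{proof}
Let $f=S_{R-4}v$ and $h=h_{R-4}$, so that $v^*\leq f^*+h^*$. By Lemmas \ref{lemmaenergy} and \ref{lemmagraded}, the weights $\sigma_i[f]$ are $(R-4)$-slow of size $\lap1$. As $\kappa_0\geq k/2+2$, Corollary \ref{corweights}(i) gives $[(f^*)^{\kappa_0}]_{\Omega^R}\lap1$.

Lemma \ref{lemmagraded} with $q=3\kappa_0/2$ shows that $\|(h^*)^{\kappa_0}\|_{L^{3/2}_{tx}}\lap1$. By the $L^6$ estimate of Lemma \ref{lemmamax}, $[(h^*)^{\kappa_0}]_{\Omega^R}\lap1$ as well. This proves the first bound in (i). Part (ii) follows because $v^*\leq1$. Lemma \ref{lemmaY} and \eqref{c4} then give the rest of (i).

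For (iii), consider $w_1=\chi(D_2/\theta)w$; the other piece is symmetric. On its spectrum $|\xi_1|\geq R$. By Bernstein's inequality in $x_2$ and by \eqref{peetre},
$$
\sup_{x_2}w_1^2\lesssim\theta\int w_1^2\,dx_2,\qquad\int(f^*)^{k+2}dx_2\lap\sigma_1[f].
$$
Lemma \ref{lemmakato} thus gives $\iint(f^*)^{k+2}w_1^2\lap\theta\|w(0)\|_2^2$. The same bound for the weight $(h^*)^{k+2}$ follows from \eqref{deg} and Lemma \ref{lemmagraded}.
\end{proof}

An interval $J$ carrying an amplitude bound can be cut into at most $1+\FF_R(J)$ regular intervals. Therefore
\begin{equation}\label{rec}
X_R(J)\lap1+\FF_R(J).
\end{equation}
To exploit this recursion we introduce the parameters
$$
\Theta=\Gamma^{3004},\qquad n_j=\Theta^{3j},\qquad\delta_j=\delta_0^{\,3^j},\qquad j\geq0.
$$
Let $a_j(m)$ be the least of $1$ and the numbers $\delta_i$ with $1\leq i\leq j$ and $n_i\leq m$. Let $\omega_j$ be the function $\omega$ built from $a_j$.

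\begin{lemma}\label{lemmaseq}
Let $n\geq n_j$ be an integer, and let $0\leq y(m)\leq y_*$ for $n\leq m\leq\Theta n$. Suppose that
$$
y(R)\leq y_0+\delta_0\max_{R/\Gamma\leq m\leq R}\omega_j(R,m)y(m),\qquad\Gamma^4n\leq R\leq\Theta n.
$$
Then $y(\Theta n)\leq2y_0+\delta_j^{1000}y_*$.
\end{lemma}

\begin{proof}
Consider one step from $R$ to $m$, and put $\gamma=\min\big(1,(R-m)/(2\Gamma^2n_j)\big)$. Since $m\geq\Gamma^3n_j$,
$$
\log(R/m)\leq\min\big(\log\Gamma,(R-m)/m\big)\leq\gamma\log\Gamma.
$$
Let $i\leq j$ be the largest index with $R-m\geq2\Gamma^2n_i$, or $i=0$ if there is none. Then $\delta_0\omega_j(R,m)\leq\delta_i$. If $i<j$, then $\gamma\leq n_{i+1}/n_j\leq3^{i+1-j}$. So in all cases
$$
\delta_0\omega_j(R,m)\leq\delta_j^{\gamma/3}.
$$
Now iterate the hypothesis from $R=\Theta n$, always moving to a maximizing $m$. Stop when $m<\Gamma^4n$. The terms containing $y_0$ add up to at most $2y_0$. If the process never stops, the remainder tends to zero. If it stops, the values of $\gamma$ add up to at least $3000$, and the remainder is at most $\delta_j^{1000}y_*$.
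\end{proof}

Consider the statement
\begin{quote}
$(\mathrm H_j)$\quad The function $a_j$ is an amplitude bound on $[0,T]\setminus\BB_j$, where $\BB_j$ is a union of at most $\delta_j^{-200}$ intervals $[l,l+1]$, $l\in\mathbb Z$.
\end{quote}
It holds for $j=0$ with $\BB_0=\emptyset$.

\begin{corollary}\label{corX}
Assume $(\mathrm H_j)$, and let $n\geq n_j$ with $\Theta n\leq\Lambda^{1/2}$. If an interval $I\subset[0,T]$ meets $b$ of the unit intervals of $\BB_j$, then
$$
X_{\Theta n}(I)\lap1+b+\delta_j^{1000}X_n(I).
$$
\end{corollary}

\begin{proof}
By \eqref{mono}, the set $I\cap\BB_j$ contributes $\lap b$. The set $I'=I\setminus\BB_j$ has at most $b+1$ components. Add \eqref{rec} over them and use \eqref{absorb}. We see that $y(m)=X_m(I')$ satisfies the hypotheses of Lemma \ref{lemmaseq} with $y_0\lap1+b$ and $y_*\lap X_n(I)$.
\end{proof}

We now prove the converse step, in which the smoothing estimate improves the amplitude bound.

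\begin{lemma}\label{lemmaamp}
If $n_{j+1}\leq\Lambda^{1/2}$, then $(\mathrm H_j)$ implies $(\mathrm H_{j+1})$.
\end{lemma}

\begin{proof}
Write $\delta=\delta_j$, $D=\delta^{-350}$ and $n=\Theta n_j$. By Corollary \ref{corX} and \eqref{mono}, for every interval $I$,
\begin{equation}\label{c5}
X_n(I)\lap1+b+\delta^{1000}|I|,\qquad b\leq\delta^{-200}.
\end{equation}
By Lemma \ref{lemmamax}(iii), the function $\|z(t)\|_\infty$ exceeds $\delta^{24}$ on at most $\delta^{-97}$ unit intervals. Let $\BB_{j+1}$ consist of all the unit intervals within distance $D$ of these or of $\BB_j$. Their number is at most
$$
(\delta^{-200}+\delta^{-97})(2D+3)\leq\delta^{-600}=\delta_{j+1}^{-200}.
$$

Fix $t\in[0,T]\setminus\BB_{j+1}$. Put $t_0=\max(0,t-D)$, $J=[t_0,t]$, and $J_\tau=J\cap[t-\tau,t]$ for $\tau\geq1$. As $J$ does not meet $\BB_j$, \eqref{c5} gives $X_n(J)\lap1$. Hence $J$ is $R$-regular for all $R\geq\Gamma n$. For such $R$ and $t'\in J$, write
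\begin{equation}\label{c6}
h_R(t')=\zeta(t')+\int_{t_0}^{t'}U(t'-t'')F_R(t'')\,dt'',
\end{equation}
where $\zeta(t')=(1-S_R)z(t')+U(t'-t_0)d_R(t_0)$. We use the seminorms
$$
|\!|\!|g|\!|\!|_\tau^2=\int_{J_\tau}\!\int(v^*)^\kappa g^2.
$$
By the Cauchy-Schwarz inequality,
\begin{equation}\label{c7}
|\!|\!|g|\!|\!|_\tau^4\leq\int_{J_\tau}\!\int(v^*)^{\kappa_0}g^2\cdot\int_{J_\tau}\!\int(v^*)^{k+2}g^2.
\end{equation}

\emph{The remote past.} If $t_0>0$, cover $[0,t_0]$ by the intervals $[t-2\tau,t-\tau]$ with $\tau=D,2D,4D,\dots$; only $O(\log L)$ of them are needed. On each, Lemma \ref{lemmagraded} with $a\equiv1$ and \eqref{c5} give
$$
\|H_R\|_{L^2_{tx}}^2\lap\delta^{-200}+\delta^{1000}\tau.
$$
Take $\theta=\delta^{48}$. Apply \eqref{deg} to the whole wave $U(t'-t_0)d_R(t_0)$, whose $L^2$ norm is $\lap1$, and apply \eqref{nondeg} to each interval. For $t'\in J_{D/2}$ we obtain
\begin{equation}\label{c8}
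\|\zeta(t')\|_\infty\lap\delta^{24}+\delta^{-48}\big(D^{-1/2}\delta^{-100}+\delta^{500}\big)\lap\delta^{24}.
\end{equation}
This is also true if $t_0=0$, since then $d_R(t_0)=0$.

For $g=\zeta$, both factors in \eqref{c7} are $\lap1$ by Lemma \ref{lemmaregular}(i). If $\tau\leq\delta^{-48}$, the second factor is $\lap\tau\delta^{48}$ by \eqref{c8}. Thus, for all $\tau\geq1$,
\begin{equation}\label{c9}
|\!|\!|\zeta|\!|\!|_\tau\lap\min(1,\tau\delta^{48})^{1/4}\leq\tau^{1/12}\delta^4.
\end{equation}

\emph{The recent past.} Define
$$
y(m)=\sup_{\tau\geq1}\tau^{-1/6}X_m(J_\tau),\qquad
\HH_R=\sup_{\tau\geq1}\tau^{-1/12}\|H_R\|_{L^2(J_\tau\times\rr^2)}.
$$
Lemma \ref{lemmagraded} gives
\begin{equation}\label{c10}
\HH_R^2\lap\eta\max_{R/\Gamma\leq m\leq R}\omega_j(R,m)y(m).
\end{equation}
We estimate the integral in \eqref{c6} in the seminorm $|\!|\!|\cdot|\!|\!|_\tau$. By Lemmas \ref{lemmaY} and \ref{lemmaregular}, the part with $t''\in J_{2\tau}$ contributes $\lap\tau^{1/12}\HH_R$.

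For $\tau'=2\tau,4\tau,\dots$, the part with $t''\in J_{2\tau'}\setminus J_{\tau'}$ coincides on $J_\tau$ with a free solution $w$. By the same lemmas,
\begin{equation}\label{c11}
\|w(0)\|_2\lap(\tau')^{1/12}\HH_R.
\end{equation}
Lemma \ref{lemmaregular}(iii) and \eqref{nondeg} give
$$
\int_{J_\tau}\!\int(v^*)^{k+2}w^2\lap\Big(\theta+\frac{\tau}{\theta^2\tau'}\Big)(\tau')^{1/6}\HH_R^2.
$$
Choose $\theta=(\tau/\tau')^{1/3}$. Then \eqref{c7}, \eqref{c11} and Lemma \ref{lemmaregular}(i) yield
$$
|\!|\!|w|\!|\!|_\tau\lap(\tau/\tau')^{1/12}(\tau')^{1/12}\HH_R=\tau^{1/12}\HH_R.
$$
There are $O(\log L)$ such terms. Combining this with \eqref{c9}, \eqref{c10} and \eqref{absorb}, we arrive at
$$
y(R)\leq\Lambda^C\delta^8+\delta_0\max_{R/\Gamma\leq m\leq R}\omega_j(R,m)y(m).
$$
Since $y(m)\lap X_n(J)\lap1$ for $m\geq n$, Lemma \ref{lemmaseq} gives $y(\Theta n)\lap\delta^8$.

\emph{The amplitude at time $t$.} Take $R=\Gamma\Theta n\leq n_{j+1}$. By \eqref{c10} and \eqref{mono}, $\HH_R\lap\delta^4$. Evaluate \eqref{c6} at $t'=t$. The part of the integral over $J_1$ is $\lap\HH_R$ in $L^\infty$, by Bernstein's inequality. For $\tau'=1,2,4,\dots$, we apply \eqref{deg}, \eqref{nondeg} and \eqref{c11} with $\theta=(\tau')^{-1/3}$. They show that the part over $J_{2\tau'}\setminus J_{\tau'}$ is $\lap(\tau')^{-1/6+1/12}\HH_R$ in $L^\infty$.

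Summing and using \eqref{c8}, we get $\|h_R(t)\|_\infty\lap\delta^4$. By \eqref{mono} and \eqref{absorb}, it follows that $\|h_m(t)\|_\infty\leq\delta^3=\delta_{j+1}$ for all $m\geq n_{j+1}$. None of the exponents hidden in $\lap$ depends on $j$, and $\BB_j\subset\BB_{j+1}$. This proves $(\mathrm H_{j+1})$.
\end{proof}

\subsection{Proof of the main result}

\begin{proof}[Proof of Proposition \ref{propmain}]
We keep the assumption \eqref{boot}. Let $j_*$ be the least integer with $3^{j_*}\geq\log L$, so that $\delta_{j_*}\leq1/L$. Since $\log\Theta\leq C\log k$, we have for large $k$
$$
\Theta^{4j_*+2}\leq(\log L)^{C\log k}\leq\Lambda^{1/2}.
$$
All the cutoffs $S_m$ used below are in this range. By Lemma \ref{lemmaamp}, $(\mathrm H_j)$ holds for every $j\leq j_*$.

We now go back down in $j$ to remove the exceptional times. Put $l_j=\Theta^{4j_*+1-j}$. We claim that
$$
X_{l_j}([0,T])\leq\delta_j^{-201},\qquad0\leq j\leq j_*.
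$$
For $j=j_*$ this follows from Corollary \ref{corX} with $n=n_{j_*}$, because $X_n([0,T])\lap L$. If it holds for $j+1$, the same corollary with $n=l_{j+1}$ gives
$$
X_{l_j}([0,T])\lap1+b+\delta_j^{1000-603},\qquad b\leq\delta_j^{-200}.
$$
This proves the claim. In the last step $b=0$, and therefore
$$
X_{l_0}([0,T])\lap1.
$$

Let $R=\Gamma l_0+4$, $f=S_{R-4}v$ and $h=h_{R-4}$. The whole interval $[0,T]$ is both $R$-regular and $(R-4)$-regular. The first property shows that the weights $\sigma_i[f]$ are $(R-4)$-slow of size $\lap1$. The second, together with \eqref{c4}, Lemma \ref{lemmamax}(ii) and \eqref{peetre}, shows that $\|h^*\|_{\MM_4}\lap1$. By \eqref{c2},
$$
(v^*)^k\lesssim\eta\big\{(f^*)^{k/2+2}+(h^*)^4\big\}.
$$
Lemma \ref{lemmaenergy}(i) and Corollary \ref{corweights} then give
\begin{equation}\label{c12}
[(v^*)^k]_\lambda\lap\eta\lambda^{-2},\qquad\lambda\geq\Lambda.
\end{equation}

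The dilation that takes $\tilde v$ to $v$ takes $u_{\leq1}$ to $g=P_{\leq\Lambda}v$. We have $|g|\lesssim v^*$ and
$$
|g^p-f^p|\lap(v^*)^{k/2}\cdot(v^*)^{\kappa/2}|P_{\leq\Lambda}h|.
$$
For $\lambda\geq2\Lambda$ we have $P_\lambda(f^p)=0$, so \eqref{c12} gives $\|P_\lambda\partial(g^p)\|_{N_\lambda}\lap\eta^{1/2}$. Undoing the dilation and using \eqref{absorb}, we conclude that
$$
\CC(u;[0,T_0])\leq\Lambda^C\delta_0\leq\delta_0^{1/2}\leq\ep/2.
$$

Thus \eqref{boot} improves itself. It also implies $E(u_{\leq1}(T_0))\lesssim\ep^2$. By Lemma \ref{lemmashort} and the smoothness of $u$ on $[0,L+1]$, there is $\tau>0$, independent of $T_0$, such that $\CC(u;[T_0,T_0+\tau])\leq\ep/2$. Starting from $T_0=0$, we reach $T_0=L$ in finitely many steps.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem2}]
Let $Z$ be $\dot H^{s_k}$ or $H^{s_k}$. Fix $u_0\in Z$ and $T>0$. The numbers $c_\lambda=\lambda^{s_k}\|P_\lambda u_0\|_2$ are square summable. By \eqref{GN}, for $s=1/2$ and for $s=s_k$,
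$$
\EE_s(u_0^{(N)})\leq C(u_0)\Big\{\sum_{\lambda\leq N}(\lambda/N)^{4/k}c_\lambda^2+\sum_{\lambda>N}(N/\lambda)^{2(s_k-s)}c_\lambda^2\Big\}.
$$
Since $s_k>1/2$, it follows that
$$
\lim_{N\to\infty}\EE_{s_k}(u_0^{(N)})=0,\qquad\sum_{N\geq2}\EE_{1/2}(u_0^{(N)})<\infty.
$$
On the other hand, the sum of $1/\log N$ over the powers of two diverges. Hence there are arbitrarily large $N\geq T$ such that, with $L=N^4$,
$$
\EE_{s_k}(u_0^{(N)})<\alpha_1^2/4,\qquad\EE_{1/2}(u_0^{(N)})<1/\log L.
$$
Fix such an $N$ with $L\geq L_0(k)$ and $(\log L)^{-1/2}\leq\alpha_1/2$. Both strict inequalities remain true in a ball of $Z$ centered at $u_0$.

For each smooth datum in this ball, Proposition \ref{propmain} gives $\CC(u^{(N)};[0,N^3T])\leq\alpha_1/2$. By Lemma \ref{lemmadiff}, the solution map is Lipschitz from these smooth data into $C([0,T];Z)\cap L^p([0,T]\times\rr^2)$. It therefore extends to the whole ball. The extensions obtained for different $u_0$ and $T$ agree where they overlap, by density. Negative times follow from the symmetry $(t,x)\mapsto(-t,-x)$. The proof is complete.
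\end{proof}

\end{document}
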